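# Decomposing hypergraphs into Hamilton cycles, wreaths and other regular spanning subgraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every large regular quasirandom $k$-uniform hypergraph decomposes into any prescribed family of regular spanning hypergraphs of bounded degree with the right total number of edges, provided that each has linearly many pairs of codegree one. This proves the Kühn–Osthus conjecture on decompositions into Hamilton $\ell$-cycles. For fixed $k$ and large $n$, it also proves the Bailey–Stevens conjecture, the Baranyai–Katona wreath conjecture and the hypergraph Oberwolfach conjecture. For graphs, it proves a conjecture of Glock, Joos, Kim, Kühn and Osthus.

## 1. Introduction

A *$k$-graph* is a $k$-uniform hypergraph, which we identify with its edge set. It is *regular* if all vertices have the same degree. For $s\mid n$, let $C(n,k,s)$ be the $k$-graph on $\mathbb Z_n$ whose edges are the intervals of length $k$ starting at multiples of $s$. A copy of $C(n,k,k-\ell)$ is a *Hamilton $\ell$-cycle*, called *tight* if $\ell=k-1$. A copy of $C(n,k,\gcd(n,k))$ is a *wreath*.

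Walecki decomposed $K_n$, for odd $n$, into Hamilton cycles. Kühn and Osthus [17] proved an analogue for Berge cycles in the complete $k$-graph $K_n^{(k)}$, and conjectured one for Hamilton $\ell$-cycles. The tight case had been conjectured by Bailey and Stevens [2]. Earlier, Baranyai and Katona conjectured that $K_n^{(k)}$ always decomposes into wreaths (see [20]).

**Previous results.** Baranyai [4] proved the wreath conjecture when $k\mid n$. Tight Hamilton decompositions were known in special cases [2, 18]. For general $n$, only approximate decompositions were known: see Frieze and Krivelevich [8], Bal and Frieze [3], Ehard and Joos [7], and Joos, Kühn and Schülke [12]. Keevash [13] constructed resolvable hypergraph designs, in which the factors have bounded components. Recently Cheng, Glock and Lane [5] proved a minimum degree version of Baranyai's theorem. They list the Bailey–Stevens conjecture as open, even for large $n$.

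For graphs, the Oberwolfach problem was solved for large $n$ by Glock, Joos, Kim, Kühn and Osthus [9]. Keevash and Staden [14] extended this to arbitrary families of 2-factors in dense quasirandom graphs. For arbitrary graphs of bounded degree, Kim, Kühn, Osthus and Tyomkyn [15] obtained approximate decompositions.

**New results.** An $n$-vertex $k$-graph $G$ is *$(\varepsilon,h,p)$-typical* if, for every family $\mathcal S$ of at most $h$ sets of $k-1$ vertices, the set
$$N_G(\mathcal S)=\{v: S\cup\{v\}\in G\text{ for all }S\in\mathcal S\}$$
has size $(1\pm\varepsilon)p^{|\mathcal S|}n$. A pair of vertices is *simple* if it lies in exactly one edge.

**Theorem 1.** *For all $k\ge2$, $\Delta\geq 1$ and $\alpha>0$ there are $h,n_0\in\mathbb N$ and $\varepsilon,\beta>0$ such that the following holds for $n\ge n_0$ and $n^{-\beta}\le p\le1$. Let $G$ be a regular $(\varepsilon,h,p)$-typical $k$-graph on $n$ vertices. Let $F_1,\dots,F_N$ be regular $k$-graphs on $n$ vertices, each with degree at most $\Delta$ and at least $\alpha n$ simple pairs. If $\sum_i|F_i|=|G|$, then $G$ decomposes into copies of $F_1,\dots,F_N$.*

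**Corollary 2.** *Fix $k\geq 2$ and $\Delta$, and let $n$ be sufficiently large.*

1. *If $1\le\ell<k$, $(k-\ell)\mid n$ and $\frac n{k-\ell}\mid\binom nk$, then $K_n^{(k)}$ decomposes into Hamilton $\ell$-cycles.*
2. *$K_n^{(k)}$ decomposes into wreaths.*
3. *Let $F$ be an $n$-vertex disjoint union of tight cycles, each of length at least $2k-1$. If $n\mid\binom nk$, then $K_n^{(k)}$ decomposes into copies of $F$.*
4. *If $F_i$ is an $r_i$-regular graph on $n$ vertices, with $r_i\le\Delta$ and $\sum_i r_i=n-1$, then $K_n$ decomposes into copies of the $F_i$.*

Part 1 is the Kühn–Osthus conjecture. Part 3 is the hypergraph Oberwolfach conjecture of Glock, Kühn and Osthus [11, Section 6]. Part 4 was conjectured in [9]; see also [11, Conjecture 6.7]. The Bailey–Stevens and wreath conjectures were posed for all $n$, and we do not settle them when $n$ is small in terms of $k$.

*Proof of Corollary 2.* The complete $k$-graph is $(\varepsilon,h,1)$-typical. Suppose that $g$ divides $n$ and $k$. Then $C(n,k,g)$ is $(k/g)$-regular, and the two ends of each of its $n/g$ edges form a simple pair. So it decomposes $K_n^{(k)}$ whenever $n\mid g\binom nk$.

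Since $n\mid k\binom nk$, this holds for $g=\gcd(n,k)$, giving part 2. Under the hypotheses of part 1 it holds for $g=\gcd(k,k-\ell)$, and $C(n,k,g)$ splits into $(k-\ell)/g$ translates of $C(n,k,k-\ell)$. In part 3, the ends of each edge again form a simple pair. In part 4, every edge is a simple pair. ∎

The hypothesis on simple pairs cannot just be dropped. If $n\equiv25\pmod{60}$, the number of edges of a $K_5^{(3)}$-factor divides $\binom n3$. But there is no decomposition into such factors, because $3\nmid n-2$.

**Method.** We reserve a sparse random subgraph, build an absorber for it, decompose almost everything else, and cover the remainder using the reserve. This scheme comes from design theory [6, 10, 13]. There are two main new ingredients. Section 3 constructs a random spanning copy of $F$ that uses all edges almost equally often. Section 5 constructs an absorber that works by permuting a few vertices inside copies that are already embedded.

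We also borrow the ideas of regularity boosting [10], embedding by successive perfect matchings [21], random packing one graph at a time [1], sorting networks as templates [16, 19], and routing through random intermediate points [22]. Polynomial constructions like the one in Lemma 10 are standard in design theory.

## 2. Conventions and tools

Fix $k,\Delta,\alpha$. Implicit constants depend only on these, and $\widetilde O$ also hides powers of $\log n$. We use typicality only for families of bounded size, with a bound independent of $h$, and we take $h$ larger than that bound. Then choose
$$1/n\ll\beta\ll\tau\ll\gamma\ll\varepsilon\ll1/h,\alpha .$$
Call $F$ *admissible* if it satisfies the hypotheses on each $F_i$ in Theorem 1.

We write $S+v$ for $S\cup\{v\}$. Two vertices are adjacent if they lie in a common edge, and distances refer to this adjacency. The *link* of $x$ in $F$ is the $(k-1)$-graph $\{f-x:x\in f\in F\}$ on the neighbours of $x$.

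All host $k$-graphs have the same vertex set $V$, of size $n$. A host is *$\theta$-bounded* if every $(k-1)$-set lies in at most $\theta n$ edges. Then every set $I$ with $|I|<k$ lies in at most $\theta n^{k-|I|}$ edges. Deleting a $\theta$-bounded graph changes $|N_G(\mathcal S)|$ by at most $|\mathcal S|\theta n$.

Call $H$ *$p$-good* if it is $(10\varepsilon,h,p)$-typical and $n^{-\gamma}\le p\le1$. In this context put $\Lambda=2/p$, so that $\Lambda^{O(1)}=n^{O(\gamma)}$. Let $\Phi$ be a $k$-graph of bounded size and let $Y\subseteq V(\Phi)$. Embedding one vertex at a time shows that every injection $Y\to V$ has
$$(1\pm O(\varepsilon))\,p^{|\Phi|-|\Phi[Y]|}\,n^{|V(\Phi)\setminus Y|}\tag{1}$$
injective extensions mapping $\Phi\setminus\Phi[Y]$ into $H$.

Besides the Chernoff–Hoeffding bounds, including those for sampling without replacement, we use four classical results.

- **Hajnal–Szemerédi.** A graph of maximum degree less than $m$ has a proper $m$-colouring whose class sizes differ by at most one.
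- **Birkhoff.** Every doubly stochastic matrix is the expectation of a random permutation matrix.
- **Batcher.** There is a sorting network on $m$ inputs with $O(m\log^2m)$ comparators.
- **Freedman.** Suppose a martingale has increments at most $c$ in absolute value and total conditional variance at most $w$. The probability that it ever moves by at least $a$ from its start is at most $2\exp(-a^2/(2w+2ca))$.

An event is *negligible* if its probability is at most $\exp(-n^{\Omega(1)})$.

## 3. One random spanning copy

### 3.1 Balanced weightings

A function $z:H\to\mathbb R$ is *balanced* if $\sum_{e\ni v}z(e)=0$ for all $v$. Write $[e]$ for the indicator of an edge. A *move* $Q=(S;a,a';b,b')$ consists of a $(k-2)$-set and four further vertices such that all four sets in
$$\chi_Q=[S+a+b]-[S+a'+b]-[S+a+b']+[S+a'+b']$$
are edges. Each $\chi_Q$ is balanced.

**Lemma 3.** *If $H$ is $p$-good and $z$ is balanced, then $z=\sum_Qc_Q\chi_Q$ with $|c_Q|=O(\|z\|_\infty p^{-3}n^{-2})$.*

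*Proof.* We build a bounded $k$-partite $k$-graph $\Phi$. Put $v_i,v_i',v_i''$ in part $i$. Let $T_i$ consist of one new vertex from each part other than $i$. Pass from $e_0=\{v_1,\dots,v_k\}$ to $\{v'_1,\dots,v'_k\}$, and then to $e''=\{v''_1,\dots,v''_k\}$, changing one vertex at a time within its part.

Consider a step from $S+x$ to $S+y$, with $x,y$ in part $i$. Take a new transversal $T^*$ of the other parts. Pass from $S$ to $T^*$ and then to $T_i$, again one vertex at a time. For each set $S'$ on the way, put $S'+x$ and $S'+y$ into $\Phi$. Consecutive sets $S'$ give moves, whose sum is $[S+x]-[S+y]-[T_i+x]+[T_i+y]$. Summing over all steps shows that
$$\Sigma=[e_0]-[e'']-\sum_i\big([T_i+v_i]-[T_i+v_i'']\big)$$
is a sum of $O(1)$ moves of $\Phi$. The edges displayed are the only edges of $\Phi$ inside $e_0\cup e''\cup\bigcup_iT_i$. As $\Phi$ is $k$-partite, the vertices of each of these moves span exactly four edges.

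For each ordered edge $\vec e$ of $H$, let $\iota_{\vec e}$ be a uniformly random embedding of $\Phi$ in $H$ sending $(v_1,\dots,v_k)$ to $\vec e$. Define
$$\mathcal Tz=\frac1{k!}\sum_{\vec e}z(e)\,\mathbb E\,\iota_{\vec e}(\Sigma).$$
By (1), this is a combination of moves with coefficients $O(\|z\|_\infty p^{-3}n^{-2})$. The term $[e_0]$ contributes exactly $z$.

Let $g$ be one of $e''$, $T_i+v_i$, $T_i+v_i''$, with $i$ arbitrary in the first case. Fix an ordered edge $\vec f$ of $H$. By (1), there is a set $U\subseteq V$ such that
$$\mathbb P\big(\iota_{\vec e}(g)=\vec f\,\big)=\frac{1\pm O(\varepsilon)}{|U|pn^{k-1}}$$
if the $i$th vertex of $\vec e$ lies in $U$, and the probability is zero otherwise. In the three cases, $U$ is respectively $V$, the prescribed image of $v_i$, and the neighbourhood of the prescribed image of $T_i$. The only exceptions are the $O(p^{-2}/n)$ fraction of these $\vec e$ that meet $\vec f$ in additional vertices, for which the probability is zero.

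There are $O(|U|pn^{k-1})$ ordered edges whose $i$th vertex lies in $U$. Since $z$ is balanced, it sums to zero over them. Hence $g$ contributes $O(\varepsilon)\|z\|_\infty$ to each edge of $H$.

So $z-\mathcal Tz$ is balanced and has norm at most $\|z\|_\infty/2$. Iterate and sum the geometric series. ∎

### 3.2 A random homomorphism

Let $H$ be $p$-good, and let $F$ be an $n$-vertex $k$-graph of maximum degree at most $\Delta$. Let $\phi_0:Y\to V$ be an injection, where $Y\subseteq V(F)$ and $|Y|\le n/2$. Put $X=V(F)\setminus Y$.

By Hajnal–Szemerédi, we can partition $X$ into $O(1)$ *classes* of size $\Omega(n)$ so that vertices in one class have pairwise distance at least 3. Order the classes, and regard $Y$ as coming before them all. Call $D\subseteq X$ *closed* if, whenever $y\in D$, it contains all earlier vertices of $X$ within distance 2 of $y$. Let $D(x)$ be the smallest closed set containing $x$. It lies in a ball of bounded radius about $x$. Call $x$ *ordinary* if $D(x)$ has distance at least 3 from $Y$. All but $O(|Y|)$ vertices are ordinary.

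We extend $\phi_0$ to a random map $\psi:V(F)\to V$, one vertex at a time. A vertex $v$ is a *candidate* for $x$ if

- $v\ne\psi(y)$ for all earlier $y$ within distance 2 of $x$, and
- $\psi(f-x)+v\in H$ for every edge $f$ whose last vertex is $x$.

Let $r(x)$ be the number of these edges. The sets $\psi(f-x)$ are distinct $(k-1)$-sets, so the set $C(x)$ of candidates has size $(1\pm O(\varepsilon))p^{r(x)}n$.

A *rule* draws each $\psi(x)$ from $C(x)$. The distribution used must depend only on $\psi|_{D(x)-x}$, and must give every candidate probability $(1\pm O(\varepsilon))p^{-r(x)}/n$. The map $\psi$ need not be injective.

Under any rule, if $D$ is a bounded closed set of ordinary vertices, each embedding $\xi$ of $F[D]$ in $H$ satisfies
$$\mathbb P(\psi|_D=\xi)=(1\pm O(\varepsilon))p^{-|F[D]|}n^{-|D|}.\tag{2}$$
For any bounded closed $D$, every map $D\to V$ has probability at most $\Lambda^{O(1)}n^{-|D|}$. So in the counts below, accidental coincidences of vertices cause only a relative error $\Lambda^{O(1)}/n$.

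**Lemma 4.** *(a) There is a rule under which $\psi(x)$ is uniform on $V$ for every ordinary $x$.*

*(b) If $Y=\emptyset$, $H$ is regular and $F$ is admissible, the classes and the rule can be chosen so that also $\sum_{f\in F}\mathbb P(\psi(f)=e)=|F|/|H|$ for every $e\in H$.*

*Proof.* (a) Define the rule class by class. If $x$ is not ordinary, choose a uniformly random candidate.

Suppose $x$ is ordinary. Let $\mu(v)$ be the unconditional probability that a uniformly random candidate equals $v$. Apply (2) to $D(x)-x$. Apply (1) to $F[D(x)]$ rooted at $x$, and to the graph obtained by duplicating $x$, rooted at both copies. This gives
$$\mu(v)=\frac{1\pm O(\varepsilon)}n,\qquad \mathbb P(v,v'\in C(x))=(1\pm O(\varepsilon))p^{2r(x)}\quad(v\ne v').$$
Start with the uniform distribution on $C(x)$. For each ordered pair of distinct candidates $v,v'$, add
$$\frac{\mu(v')-\mu(v)}{n\,\mathbb P(v,v'\in C(x))}$$
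to the conditional probability of $v$. These changes sum to zero, and they alter each probability by $O(\varepsilon)p^{-r(x)}/n$ in total. The unconditional probability of $v$ becomes $\mu(v)+\sum_{v'}(\mu(v')-\mu(v))/n=1/n$. As there are $O(1)$ classes, the implicit constants stay bounded.

(b) Let $r$ be the degree of $F$. Choose simple pairs $x_jy_j$, for $1\le j\le s$, at mutual distance at least 3, with $s=\Omega(n)$ and $s\le n/4$. Let $f_j$ be the edge containing $x_jy_j$. Make $\{x_j\}_j$ and $\{y_j\}_j$ the last two classes, and let $X_0$ be the union of the other classes. Take the rule from (a), and set
$$z(e)=\frac{|F|}{|H|}-\sum_{f\in F}\mathbb P(\psi(f)=e).$$
Both terms sum to $r$ over the edges at any vertex, so $z$ is balanced. By (1) and (2), $\|z\|_\infty=O(\varepsilon p^{-1}n^{1-k})$. Lemma 3 gives $z=\sum c_Q\chi_Q$ with $|c_Q|=O(\varepsilon p^{-4}n^{-k-1})$.

Given $\psi|_{X_0}$, the pairs $(\psi(x_j),\psi(y_j))$ are independent. Call a value of the $j$th pair *feasible* if its conditional probability is positive. That probability is then $(1\pm O(\varepsilon))p^{1-2r}n^{-2}$.

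For a move $Q=(S;a,a';b,b')$, let $E_{j,Q}$ be the event that $\psi(f_j\setminus\{x_j,y_j\})=S$ and that all four pairs in $\{a,a'\}\times\{b,b'\}$ are feasible. Duplicate both $x_j$ and $y_j$ in $F[D(y_j)]$, and root the resulting graph at the vertices of the four copies of $f_j$. Then (1) and (2) give
$$\mathbb P(E_{j,Q})=\Omega(p^{4r-4}n^{2-k}).$$
Whenever $E_{j,Q}$ holds, add $c_Q/(s\,\mathbb P(E_{j,Q}))$ to the conditional probabilities of $(a,b)$ and $(a',b')$. Subtract the same amount from those of $(a',b)$ and $(a,b')$.

Given $\psi|_{X_0}$, a feasible pair $(a,b)$ is affected by $O(p^{2r+1}n^2)$ moves, as there are $O(p^rn)$ choices for $a'$ and then $O(p^{r+1}n)$ for $b'$. Its probability therefore changes by
$$O(p^{2r+1}n^2)\cdot O(\varepsilon p^{-4r}n^{-4})=O(\varepsilon p^{1-2r}n^{-2}).$$
The separate conditional distributions of $\psi(x_j)$ and $\psi(y_j)$ do not change, and the modification depends only on values in $D(y_j)$. So we still have a rule satisfying (a).

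Because the pairs are simple, every edge other than the $f_j$ has at most one vertex outside $X_0$. The distribution of its image is therefore unchanged. The distribution of each $\psi(f_j)$ changes by exactly $z/s$, as required. ∎

### 3.3 Making the map bijective

**Proposition 5.** *There is a constant $K\ge h$, depending only on $k,\Delta,\alpha$, such that the following hold in the setting of Section 3.2.*

*(a) If $|Y|\le\Lambda^{-K}n$, there is a random bijection $\phi:V(F)\to V$ extending $\phi_0$ and mapping $F\setminus F[Y]$ into $H$, such that*
$$\mathbb P(\phi|_D=\xi)\le\Lambda^Kn^{-|D|}$$
*for every $D\subseteq X$ with pairwise distances at most 2 and every $\xi:D\to V$.*

*(b) If $Y=\emptyset$, $H$ is regular and $F$ is admissible, we may also require $\mathbb P(e\in\phi(F))=(1\pm n^{-\gamma})|F|/|H|$ for every $e\in H$.*

*Proof.* Take the rule from Lemma 4. By Hajnal–Szemerédi, refine the classes into *layers* $X_1,\dots,X_m$, each of size $\Omega(n)$, so that no $D(x)$ meets a layer twice. Here $m=O(1)$. Put
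$$\nu=\lfloor n^{1/(m+1)}\rfloor,\qquad\delta=\nu^{-1/3}+|Y|/n.$$
We choose $K$ last, so that every error $\delta\Lambda^{O(1)}$ below is small. When $Y=\emptyset$, these errors are $o(n^{-\gamma})$.

Split $X_j$ into *groups* of size between $\nu^j$ and $2\nu^j$. Spread the non-ordinary vertices evenly, so that they form an $O(\delta)$ fraction of each group. Partition $V\setminus\phi_0(Y)$ uniformly at random into sets $V_B$, one for each group $B$, with $|V_B|=|B|$.

For any polynomially many functions $g:V\to[0,\Lambda^{O(1)}]$ specified in advance, Hoeffding's bound shows that, outside a negligible event,
$$\frac1{|B|}\sum_{v\in V_B}g(v)=\frac1n\sum_{v\in V}g(v)\pm\delta\Lambda^{O(1)}\quad\text{for every }B.\tag{3}$$
Each function used below is specified by $O(1)$ vertices of $F$ and $H$, so there are only polynomially many. We abort if (3) fails for any of them.

*Embedding a group.* Treat the groups in order of their layers. On reaching $B\subseteq X_j$, let $\kappa_x(v)/n$ be the probability that the rule assigns $v$ to $x$, given the values of $\phi$ so far. Consider the matrix
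$$a_{xv}=\kappa_x(v)/|B|\qquad(x\in B,\ v\in V_B).$$
Its nonzero entries are at least $1/(2|B|)$. By (3), its row sums are $1\pm\delta\Lambda^{O(1)}$. By typicality and (3), any two rows $x,x'$ have $n_{xx'}\ge p^{2\Delta}|B|/4$ common nonzero columns.

Put $\eta_j=\delta\Lambda^{K_j}$, where the large constants $K_1,\dots,K_m$ are chosen in turn. Abort unless all column sums are $1\pm\eta_j$.

Otherwise, rescale the columns to have sum 1. The row sums become $s_x=1\pm O(\eta_j)$, and their average is 1. For each $x\neq x'$ and each of their common nonzero columns $v$, add $(s_{x'}-s_x)/(|B|n_{xx'})$ to the entry $(x,v)$. This preserves the column sums and makes each row sum 1. We obtain a doubly stochastic matrix with entries $(1\pm\eta_j\Lambda^{O(1)})a_{xv}$. By Birkhoff's theorem, we can choose a random bijection $\phi:B\to V_B$ with
$$\mathbb P(\phi(x)=v\mid\text{the past})=(1\pm\eta_j\Lambda^{O(1)})\kappa_x(v)/|B|.\tag{4}$$
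In particular, $\phi(x)$ is always a candidate for $x$.

*Aborting is negligible.* Fix a partition satisfying (3), a group $B\subseteq X_j$ and $v\in V_B$. At each time before $B$ is embedded, define
$$\Pi_x=n\,\mathbb P(\psi(x)=v\mid\psi\text{ agrees with }\phi\text{ so far}),\qquad\Pi=\frac1{|B|}\sum_{x\in B}\Pi_x.$$
Always $\Pi_x\le\Lambda^{O(1)}$. Initially $\Pi=1\pm\delta\Lambda^{O(1)}$, by Lemma 4(a). When we reach $B$, the value of $\Pi$ is the sum of column $v$.

Embedding another group $B'$ changes $\Pi_x$ only if $B'$ meets $D(x)$. In that case $B'$ is in an earlier layer and meets $D(x)$ in a single vertex $y$. The new value of $\Pi_x$ is $g(\phi(y))$ for some function $g$, and the old value is $\frac1n\sum_w\kappa_y(w)g(w)$. By (3) and (4), the expected change has size at most $\eta_{j-1}\Lambda^{O(1)}$. Each $\Pi_x$ changes $O(1)$ times, so the total drift of $\Pi$ is also at most $\eta_{j-1}\Lambda^{O(1)}$. For $j=1$ nothing changes.

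Let $t_{B'}$ count the $x\in B$ for which $D(x)$ meets $B'$. Then $t_{B'}=O(|B|/\nu)$ and $\sum_{B'}t_{B'}=O(|B|)$. Embedding $B'$ changes $\Pi$ by at most $\Lambda^{O(1)}t_{B'}/|B|$, and the squares of these bounds sum to at most $\Lambda^{O(1)}/\nu$. By Freedman's inequality, outside a negligible event the martingale part of $\Pi$ moves by at most $\nu^{-1/3}\Lambda^{O(1)}$.

Thus, if $K_j$ is large enough in terms of $K_{j-1}$, aborting is negligible. We condition on not aborting.

*The local distribution.* Fix $x$ and an injection $\xi:D(x)\to V\setminus\phi_0(Y)$. The vertices $y\in D(x)$ lie in distinct groups $B(y)$. The probability that $\xi(y)\in V_{B(y)}$ for all of them is $(1\pm O(\delta))\prod_y(|B(y)|/n)$. Multiplying by the conditional probabilities (4) gives
$$\mathbb P(\phi|_{D(x)}=\xi)=(1\pm\delta\Lambda^{O(1)})\,\mathbb P(\psi|_{D(x)}=\xi).$$
The conditioning is harmless, because either both sides vanish or the right side is at least $n^{-O(1)}$.

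A set $D$ as in (a) lies in $D(x)$, where $x$ is its last vertex. Summing over $\xi$ proves (a). It also proves (b), by Lemma 4(b), since maps that are not injective on $D(x)$ contribute relative error $\Lambda^{O(1)}/n$. ∎

## 4. Packing many copies

In both lemmas of this section, $H$ is $(5\varepsilon,h,p)$-typical with $n^{-\gamma}\le p\le1$.

**Lemma 6.** *Suppose $H$ is regular and $\mathcal F$ is a family of admissible $k$-graphs with $|H|$ edges in total. Then some subfamily packs into $H$ with a $2n^{-\gamma}$-bounded remainder.*

*Proof.* Remove the members of $\mathcal F$ one at a time using Proposition 5(b). Let $H_t$ be the remainder after $t$ steps, which is regular, and put $p_t=p|H_t|/|H|$. Stop when $p_t<n^{-\gamma}$ or when $H_t$ is not $(10\varepsilon,h,p_t)$-typical. It suffices to show that failure of typicality is negligible.

Write $p_{t+1}=(1-q_t)p_t$. Then $q_t=\Theta(p_t^{-1}n^{1-k})$ and $\sum_tq_t=O(\log n)$. Fix a family $\mathcal S$ of size $s\le h$, and put
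$$\zeta_t=|N_{H_t}(\mathcal S)|/(p_t^sn).$$
By Proposition 5(a), two given intersecting edges are both removed in one step with probability at most $n^{-k+O(\gamma)}$. So each vertex leaves $N_{H_t}(\mathcal S)$ with probability $(1\pm O(n^{-\gamma}))sq_t$. At most $s\Delta$ vertices leave in one step. Conditional on the past, we therefore have
$$|\mathbb E(\zeta_{t+1}-\zeta_t)|=O(n^{-\gamma}q_t),\qquad\mathbb E|\zeta_{t+1}-\zeta_t|=O(q_t),\qquad|\zeta_{t+1}-\zeta_t|\le n^{-1/2}.$$
The total drift is $o(1)$, and the total conditional variance is $O(n^{-1/2}\log n)$. By Freedman's inequality, it is negligible that $\zeta_t$ ever moves by $\varepsilon$. Take a union bound over $\mathcal S$. ∎

**Lemma 7.** *Let $n^{-1/2}\le\sigma\le\Lambda^{-3K}/\log n$. Let $F_i$ be $n$-vertex $k$-graphs of maximum degree at most $\Delta$. Let $\phi_i:Y_i\to V$ be injections, with $Y_i\subseteq V(F_i)$ and $|Y_i|\le\Lambda^{-K}n$. Suppose that, for every $I\subseteq V$ with $|I|<k$,*
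$$\big|\{(i,f):f\in F_i,\ \phi_i(f\cap Y_i)=I\}\big|\le\sigma n^{k-|I|}.$$
*Then the $\phi_i$ extend to bijections under which the graphs $F_i\setminus F_i[Y_i]$ have edge-disjoint images in $H$, and the union of these images is $\sqrt\sigma$-bounded.*

*Proof.* Apply Proposition 5(a) successively to the unused part of $H$, stopping if the used part ceases to be $\sqrt\sigma$-bounded. Until then the unused part is $p$-good, as $\sqrt\sigma=o(p^h)$.

For a fixed edge $e$, the conditional probabilities of using $e$ sum to at most
$$\sum_{I\subsetneq e}\sigma n^{k-|I|}\cdot k!\,\Lambda^Kn^{|I|-k}=O(\sigma\Lambda^K)=o(\sqrt\sigma).$$
So the conditional expected increases in the degree of any $(k-1)$-set sum to $o(\sqrt\sigma\,n)$. Each increase is at most $\Delta$. Freedman's inequality and a union bound show that stopping is negligible. ∎

## 5. The absorber

From now on, $G$ and $p$ are as in Theorem 1. Put $\rho=n^{-\tau}$ and $N_1=\lceil\rho^{1/6}n^{k-1}\rceil$.

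**Proposition 8.** *Let $J$ be a $(k-1)$-graph with a vertex of degree one. Let $\mathcal F_1$ consist of $N_1$ admissible $k$-graphs, each having $\Omega(n)$ vertices with link isomorphic to $J$. Let $L_0\subseteq R\subseteq G$, where $R$ is $2\rho$-bounded and $|R|\ge2$.*

*Then there is a $\rho^{1/15}$-bounded $A\subseteq G\setminus R$ such that $A\cup L$ decomposes into the members of $\mathcal F_1$ for every $L\subseteq R$ with the same vertex degrees as $L_0$.*

### 5.1 Two auxiliary lemmas

A *circulation* on a graph is a function on ordered adjacent pairs with $f(x,y)=-f(y,x)$ and $\sum_yf(x,y)=0$ for all $x$.

**Lemma 9.** *Every integer circulation $f$ on the cube $\{0,1\}^d$ is an integer combination of unit circulations around two-dimensional faces, with coefficients at most $\|f\|_\infty+d^22^d$ in absolute value.*

*Proof.* Let $f_i(x)$ be the flow out of $x$ in direction $i$. Let $E_i$ average over coordinate $i$, and put $E_{<i}=E_1\cdots E_{i-1}$. Then $E_if_i=0$ and $\sum_if_i=0$. For $j<i$ put
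$$g_{ij}=E_{<j}(1-E_j)f_i.$$
This function changes sign when coordinate $i$ or $j$ is flipped, and $|g_{ij}|\le\|f\|_\infty$. So the flow equal to $g_{ij}$ in direction $i$ and $-g_{ij}$ in direction $j$ is a combination of the $ij$-faces, with coefficients at most $\|f\|_\infty$. The sum of these flows has $i$th component
$$\sum_{j<i}g_{ij}-\sum_{j>i}g_{ji}=(f_i-E_{<i}f_i)+E_{<i}(1-E_i)\sum_{j\le i}f_j=f_i.$$
This represents $f$ with real coefficients. Rounding them leaves an integer circulation $f'$ with $|f'|\le d$.

Let $P_x$ be the unit flow from $0$ to $x$ along the path that changes coordinates in increasing order. Conservation of flow gives
$$f'=\sum_{xy}f'(x,y)\,(P_x+\overrightarrow{xy}-P_y),$$
where each of the $d2^{d-1}$ edges is taken once. Each bracket is zero or the boundary of a ladder of distinct faces. The bound follows. ∎

**Lemma 10.** *Let $2\le t\le4$, and let $P_0,\dots,P_{t-1}$ be $(k-1)$-sets, not necessarily distinct, containing a common $(k-2)$-set $C$. Using $O(1)$ new "private" vertices, one can construct a $(k-1)$-graph $\Psi$, each edge of which contains a private vertex, and decompositions $\mathcal D_j$ of $\Psi\cup\{P_j\}$ into copies of $J$, such that:*

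1. *any two members, of the same or different decompositions, share at most $k-1$ vertices;*
2. *the non-private vertices of each member of $\mathcal D_j$ lie in $P_j$;*
3. *$|\mathcal D_j|$ depends only on $J$, and at most a quarter of its members contain a non-private vertex.*

*Proof.* Fix a prime $q\ge\max(4k,|V(J)|)$ and regard $V(J)$ as a subset of $\mathbb F_q$. Consider the complete blow-up of $J$ on $V(J)\times\mathbb F_q$. A polynomial $g$ gives a copy of $J$ through $x\mapsto(x,g(x))$.

Let $\mathcal D_j$ consist of the $q^{k-1}$ copies given by polynomials of degree at most $k-1$ in which $x^{k-1}$ has coefficient $j$. By interpolation, each $\mathcal D_j$ decomposes the blow-up. Two different polynomials give copies sharing at most $k-1$ vertices.

Let $u$ have degree one in $J$, and let $e$ be its edge. Identify $(e-u)\times\{0\}$ with $C$, and make all other vertices of the blow-up private. Let $\Psi$ be the blow-up without the edge $e\times\{0\}$. In the member of $\mathcal D_j$ containing that edge, replace $(u,0)$ by the vertex of $P_j\setminus C$.

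Since $u$ has degree one, this changes only that edge, which becomes $P_j$. Two modified copies now meet within $P_j$, and no other intersection grows. At most $(k-1)q^{k-2}$ members of $\mathcal D_j$ contain a non-private vertex. ∎

### 5.2 An abstract absorber

Let $\mathcal L$ be the family of all $L\subseteq R$ with the same degrees as $L_0$. We first build the absorber on $V$ together with new *virtual* vertices. The vertices of $V$ are called *real*.

A *box* has several possible states, and in each state it *takes* certain $k$-sets. We use three kinds.

- A *choice* takes exactly one of two or three specified $k$-sets.
- A *switch* $(W;S_1,\dots,S_t)$ consists of pairwise disjoint sets with $|W|=t\in\{2,3,4\}$ and $|S_i|=k-1$. For any ordering $w_1,\dots,w_t$ of $W$, it can take $S_1+w_1,\dots,S_t+w_t$.
- A *$J$-switch* $(W;J_1,\dots,J_t)$ is defined in the same way, with vertex-disjoint copies $J_i$ of $J$ in place of the $S_i$. It takes all sets $S+w_i$ with $S\in J_i$, for $1\le i\le t$.

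The sets that a box can take are its *terminals*. A *system* is a family of boxes together with a set $A^*$ of *internal* $k$-sets, each containing a virtual vertex. The system *works* if, for every $L\in\mathcal L$, the boxes can be set to take every member of $A^*\cup L$ exactly once, and nothing else.

We begin with a working system of choices and convert it into a working system of $J$-switches.

**Step 1: choices.** Take a sorting network with $|R|$ inputs. By a *wire* we mean a segment from an input or comparator to the next comparator or output. Label the input wires by the edges of $R$, and all other wires by disjoint new $k$-sets. Given $L$, feed its indicator into the network.

We want each comparator to take its inputs of value 1 and its outputs of value 0. Let its inputs be $e_1,e_2$, its larger output $e_3$ and its smaller output $e_4$. It must then take one of
$$\{e_1,e_2\},\quad\{e_1,e_4\},\quad\{e_2,e_4\},\quad\{e_3,e_4\}.$$
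The two choices $\{e_1,e_2,e_3\}$ and $\{e_2,e_4\}$ can do this.

Every intermediate wire is taken once, and the inputs taken are exactly $L$. The outputs taken depend only on $|L|=|L_0|$. Declaring those outputs and all intermediate wires internal gives a working system.

**Step 2: removing three-way choices.** Replace each choice $\{e_1,e_2,e_3\}$ by a switch $(\{w_1,w_2,w_3\};S_1,S_2,S_3)$ on new vertices and the five choices
$$\{e_i,S_1+w_i\}\quad(i=1,2,3),\qquad\{S_j+w_1,S_j+w_j\}\quad(j=2,3).$$
Declare the seven new sets listed here internal. To take $e_i$, use the ordering of the switch that interchanges $w_1$ and $w_i$. The five choices can then take $e_i$ and the four remaining new internal sets.

There are now $\widetilde O(\rho n^k)$ boxes. Each virtual vertex and each edge of $R$ occurs in $O(1)$ of them.

**Step 3: routing through a cube.** Put $M=\sqrt\rho\,n^{k-1}$. Choose $2^d$ real vertices, called *hubs*, where $\sqrt\rho\,n/2<2^d\le\sqrt\rho\,n$. Let $\Gamma$ be a $d$-dimensional cube on the hubs. Attach every other vertex to a hub as a leaf, spreading the real vertices evenly and the virtual vertices evenly. A hub and its leaves together have $\widetilde O(M)$ incidences with choices.

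For each choice $\{e,e'\}$, write $e=\{v_1,\dots,v_k\}$ and $e'=\{v_1',\dots,v_k'\}$. For each $i$, walk from $v_i$ to its hub, then to an independent uniformly random hub, then to the hub of $v_i'$, and finally to $v_i'$. In each of the two middle phases, correct the coordinates in order. Allowing pauses at hubs, each walk has exactly $2d+2$ steps.

After $s$ coordinate corrections in the first of these phases, a given hub can be reached from $2^s$ starting hubs, each with probability $2^{-s}$. The second phase is symmetric. So each hub has $\widetilde O(M)$ expected visits. By Chernoff's bound, we can fix the walks so that each hub has $\widetilde O(M)$ visits.

For the choice $\{e,e'\}$, attach a new leaf $z_{i,s}$ to the position of its $i$th walk at time $s$. Put $Z_s=\{z_{1,s},\dots,z_{k,s}\}$. Move $k$ tokens through the positions
$$e,\ Z_0,\ Z_1,\ \dots,\ Z_{2d+2},\ e'.$$
In each transition, move the tokens one after another, each along a path of length at most three in $\Gamma$. After removing loops, we obtain distinct $k$-sets $e=g_0,g_1,\dots,g_m=e'$. Each intermediate set contains one of the new leaves.

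Declare the intermediate sets internal, and replace $\{e,e'\}$ by the choices $\{g_{j-1},g_j\}$. Together these can take all the intermediate sets and either one of $e,e'$. So the system still works.

Every choice now has the form $\{S+x,S+y\}$ with $xy\in\Gamma$. We call it an *$xy$-choice*, and say that it *selects* $x$ or $y$.

**Step 4: cancelling circulations.** Fix a valid setting for each $L\in\mathcal L$. Let $f_L(x,y)$ be the number of $xy$-choices selecting $y$ for $L$, minus the corresponding number for $L_0$.

The vertex degrees of $A^*\cup L$ do not depend on $L$, and all states of a switch have the same vertex degrees. Hence $f_L$ is a circulation on $\Gamma$. Since $\Gamma$ is a cube with trees attached, $f_L$ is supported on the cube. We have $\|f_L\|_\infty=\widetilde O(M)$ and $2^d\le M$. By Lemma 9, $f_L$ is an integer combination of faces, with coefficients bounded by an integer $M'=\widetilde O(M)$ independent of $L$.

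For each face $x_1x_2x_3x_4$, add $2M'$ copies of the following gadget. It consists of a switch $(\{x_1,\dots,x_4\};S_1,\dots,S_4)$ with new sets $S_i$, and the four choices $\{S_i+x_i,S_i+x_{i+1}\}$, with indices modulo 4. The eight terminals of these choices are internal.

The gadget has two valid settings: the $i$th choice selects $x_i$ for all $i$, or it selects $x_{i+1}$ for all $i$. In both, the switch takes the other four internal sets. For $L_0$, set $M'$ copies each way. Reversing one copy adds a unit circulation around the face, in whichever direction we wish. We can therefore cancel $f_L$.

In the resulting settings, *the number of $xy$-choices selecting $x$ is independent of $L$*, for every $xy\in\Gamma$.

**Step 5: removing all choices.** Fix $xy\in\Gamma$, and write $\bar x=y$ and $\bar y=x$. Take a sorting network on the values $\{x,y\}$, with one input for each $xy$-choice. Label its wires by disjoint new $(k-1)$-sets. When a wire $T$ carries the value $w$, we arrange that $T+\bar w$ is taken at its start. Unless $T$ is an output, $T+w$ is taken at its end.

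Replace the choice $\{S+x,S+y\}$ by the switch $(\{x,y\};S,T)$, where $T$ is its input wire. If the choice selected $w$, this switch takes $S+w$ and $T+\bar w$, and $T$ carries $w$.

For a comparator with inputs $T_1,T_2$ and outputs $T_3,T_4$, take a new vertex $z$ and add the two switches
$$(\{x,y,z\};T_i,T_3,T_4)\qquad(i=1,2).$$
If the comparator sends the value $w$ from $T_i$ to $T_j$, the $i$th switch takes $T_i+w$, $T_j+\bar w$ and $T_{7-j}+z$.

Thus $T_3+z$ and $T_4+z$ are each taken once. So are $T+x$ and $T+y$, for every wire $T$ that is not an output of the network. By Step 4, the set taken on each output wire is independent of $L$. Declare all these sets internal. Doing this for every edge of $\Gamma$ gives a working system of switches. It has two further properties.

- **(S1)** Every virtual vertex lies in $O(1)$ switches.
- **(S2)** For $I\subseteq V$ with $|I|<k$, at most $\widetilde O(\sqrt\rho\,n^{k-|I|})$ switches have a terminal containing $I$.

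Indeed, after Step 3 every real vertex lies in $\widetilde O(M)$ boxes. Every virtual vertex lies in $O(1)$ boxes, because the interiors of the walks use only hubs. Step 4 adds $\widetilde O(M)$ boxes at each hub and none at other old vertices.

If there are $m$ choices on $xy$, Step 5 replaces each by one switch. It also adds $O(m\log^2m)$ switches whose only old vertices are $x$ and $y$. If $x$ or $y$ is virtual, then $m=O(1)$. This proves (S1), and (S2) for $|I|\le1$.

A terminal with two or more real vertices can arise only from a first or last transition in Step 3, at some $e\in R$. Its real vertices then lie in $e$, and each $e$ accounts for $O(1)$ such switches. Since $R$ is $2\rho$-bounded, (S2) follows.

**Step 6: from switches to $J$-switches.** Consider a switch $(W;S_1,\dots,S_t)$. Take new vertices $c_1,\dots,c_{k-2}$ and $u_1,\dots,u_{t-1}$. Writing $S_i=\{s_{i,1},\dots,s_{i,k-1}\}$, put
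$$S_i^a=\{c_1,\dots,c_a,s_{i,a+1},\dots,s_{i,k-1}\}\quad(0\le a\le k-2),\qquad T_j=\{c_1,\dots,c_{k-2},u_j\}.$$
For each $i$ and each $1\le a\le k-1$, apply Lemma 10 with $P_0=S_i^{a-1}$. For $j\ge1$, take $P_j=S_i^a$ if $a\le k-2$, and $P_j=T_j$ if $a=k-1$. Call the results $\Psi(i,a)$ and $\mathcal D_j(i,a)$.

For fixed $a$ and $j$, partition the members of $\mathcal D_j(1,a),\dots,\mathcal D_j(t,a)$ into $t$-tuples with one member from each family. By property 3 of Lemma 10, we can ensure that each tuple has at most one member containing a non-private vertex. The members of a tuple are then vertex-disjoint, so with $W$ they form a $J$-switch.

To imitate the state $(w_1,\dots,w_t)$ of the original switch, join every member of $\mathcal D_j(i,a)$ to $w_{i+j}$, with indices modulo $t$. This is a valid state of each new $J$-switch. Each of the following sets is joined exactly once to every vertex of $W$:

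- each edge of $\Psi(i,a)$, as $j$ varies;
- each $T_j$, as $i$ varies;
- each $S_i^a$ with $a\ge1$, which gets $w_i$ from $\mathcal D_0(i,a+1)$ and the other vertices from the $\mathcal D_j(i,a)$ with $j\ge1$.

These $(k-1)$-sets are distinct, and each contains a new vertex. Declare the resulting $k$-sets internal. The only other sets taken are the $S_i+w_i$. So replacing every switch in this way gives a working system of $J$-switches.

The *cells* of a $J$-switch $(W;J_1,\dots,J_t)$ are the sets $V(J_i)+w$ with $w\in W$. Every internal set lies in a cell. The system has the following properties.

- **(P1)** Every virtual vertex lies in $O(1)$ $J$-switches.
- **(P2)** Every $I\subseteq V$ with $|I|<k$ lies in $\widetilde O(\sqrt\rho\,n^{k-|I|})$ cells.
- **(P3)** Every $k$-subset of the vertex set of a copy of $J$ contains a virtual vertex, lies in no other copy, and is not internal.

The first two follow from (S1) and (S2), since the real vertices of a cell lie in a terminal of the original switch.

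For (P3), such a $k$-set contains a private vertex, by property 2 of Lemma 10. Property 1 then shows that it lies in no other copy. Every internal set containing that private vertex meets $W$, whereas the copy avoids $W$.

### 5.3 Placing the absorber in $G$

Put $\theta=\rho^{1/3}$. We construct a map $\pi$ from all the vertices to $V$, equal to the identity on $V$, with three properties.

- **(E1)** $\pi$ is injective on each $J$-switch.
- **(E2)** The $k$-sets that lie in a cell and contain a virtual vertex are mapped to distinct edges of $G\setminus R$.
- **(E3)** Every $I\subseteq V$ with $|I|<k$ lies in the images of at most $\theta n^{k-|I|}$ cells.

Place the virtual vertices one at a time. The *trace* of a cell is the image of its real and already placed vertices. Let $\lambda(I)$ count the cells whose trace contains $I$. Put
$$\theta_j=\rho^{2/5}(p^{-h}\log n)^j\qquad(0\le j<k).$$
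Since $\beta\ll\tau$, we have $2\theta_j\le\theta$. A set $I$ with $|I|<k$ is *full* if $\lambda(I)\ge\theta_{|I|}n^{k-|I|}$. A $k$-set $I$ is full if $\lambda(I)\ge1$. We maintain
$$\lambda(I)\le2\theta_{|I|}n^{k-|I|}\qquad(|I|<k),$$
which holds initially by (P2).

To place $z$, let $\mathcal I$ consist of all subsets of size less than $k$ of the traces of cells containing $z$. By (P1), $|\mathcal I|=O(1)$. The $(k-1)$-sets in $\mathcal I$ have at least $p^hn/2$ common neighbours $v$ in $G\setminus R$.

Exclude each $v$ for which $I+v$ is full for some $I\in\mathcal I$. Since $\sum_{v\notin I}\lambda(I+v)=O(\lambda(I))$, this excludes $O(p^hn/\log n+\theta n)=o(p^hn)$ vertices. Also exclude the current images of all $J$-switches that share a virtual vertex with a $J$-switch containing $z$. By (P1), these are $O(1)$ further vertices. Let $\pi(z)$ be any remaining $v$.

Only sets that were not full have their counts increased, and only by $O(1)$. So the invariant persists, giving (E3). The last exclusion makes $\pi$ injective on the union of any two $J$-switches sharing a virtual vertex. This gives (E1), and shows that distinct $k$-sets completed at the same step have distinct images. Those completed at different steps have distinct images because we avoid full $k$-sets. This gives (E2).

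Let $H^*$ be the set of edges obtained in (E2). By (E3), it is $O(\theta)$-bounded.

There are at most $\theta n^k$ $J$-switches, and the image of each meets the images of $O(\theta n^{k-1})=o(N_1)$ others. We can therefore assign them greedily to the members of $\mathcal F_1$ so that each member receives $O(\rho^{1/6}n)$ of them, with pairwise disjoint images.

In each $F_i\in\mathcal F_1$, choose *centres* with link $J$ at pairwise distance at least 4, using $t$ centres for each assigned $J$-switch $(W;J_1,\dots,J_t)$. Map these $t$ centres onto $\pi(W)$ and their links onto $\pi(J_1),\dots,\pi(J_t)$. This defines an injection on the set $Y_i$ of centres and their neighbours.

An edge of $F_i$ not contained in $Y_i$ contains no centre and meets the vertex set of at most one of these links. By (E3) and the value of $N_1$, Lemma 7 applies in $G\setminus(R\cup H^*)$ with $\sigma=\rho^{1/7}$. Use it to extend all these injections to bijections. Let $A$ consist of

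- the edges of $\pi(A^*)$;
- the images of the edges of the $F_i[Y_i]$ that contain no centre;
- the edges supplied by Lemma 7.

By (P3) and (E2), all these edges are distinct and lie in $G\setminus R$. Their union is $\rho^{1/15}$-bounded.

Given $L\in\mathcal L$, set the $J$-switches to take exactly $A^*\cup L$. For each $J$-switch, permute the images of its centres according to its state. Each map $V(F_i)\to V$ remains a bijection, and only the edges through centres change. Those edges now cover $\pi(A^*)\cup L$ exactly once. The resulting copies therefore decompose $A\cup L$. This proves Proposition 8. ∎

## 6. Proof of Theorem 1

Let $\mathcal F=(F_1,\dots,F_N)$, so that $N=\Theta(pn^{k-1})$. For a subfamily $\mathcal F'$, let $r(\mathcal F')$ be the sum of the degrees of its members. Then $G$ has degree $r(\mathcal F)$.

Each $F_i$ has $\Omega(n)$ vertices lying in simple pairs, and the link of such a vertex has a vertex of degree one. There are $O(1)$ possible links. By the pigeonhole principle, we can choose $J$ and $\mathcal F_1\subseteq\mathcal F$ as in Proposition 8. Choose also a disjoint subfamily $\mathcal F_0$ with $N_0=\lceil n^{k-1-\gamma/2}\rceil$ members.

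**The reserve and the absorber.** Include each edge of $G$ in $R$ independently with probability $\rho$. By Chernoff's bound, we may assume that $R$ is $(2\varepsilon,h,\rho p)$-typical, and hence $2\rho$-bounded. Since $\beta\ll\tau\ll\gamma$, Lemma 7 is available in $R$ with $\sigma=n^{-\gamma/3}$.

Apply it with no prescribed vertices to pack $\mathcal F_0$ into $R$, and let $P_0$ be the union of the copies. This packing serves only to fix a degree sequence. Put $L_0=R\setminus P_0$, and take $A$ from Proposition 8. Then $A\cup R=(A\cup L_0)\cup P_0$ is regular of degree $r(\mathcal F_1)+r(\mathcal F_0)$.

**The approximate decomposition.** The graph $G\setminus(A\cup R)$ is regular and $(5\varepsilon,h,p)$-typical. It has exactly as many edges as the members of $\mathcal F\setminus(\mathcal F_0\cup\mathcal F_1)$ together. Lemma 6 packs all of these except a subfamily $\mathcal F_2$, and leaves a $2n^{-\gamma}$-bounded remainder $B$. This remainder is regular of degree $r(\mathcal F_2)$. In particular, $|\mathcal F_2|\le2n^{k-1-\gamma}$.

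**Covering the remainder.** Split $B$ greedily into $N_0$ matchings, each with $O(n^{1-\gamma/2})$ edges, and assign one to each member of $\mathcal F_0$. In that member, choose the same number of edges at pairwise distance at least 2, and map them onto the matching. Prescribe no vertices in the members of $\mathcal F_2$.

For $I\ne\emptyset$, the count in Lemma 7 is at most $\Delta$ times the number of edges of $B$ containing $I$. For $I=\emptyset$, it is $O(n^{k-\gamma/2})$. So Lemma 7 completes these maps using edges of $R$. We obtain a decomposition of $B\cup P$ into the members of $\mathcal F_0\cup\mathcal F_2$, for some $P\subseteq R$.

**Absorption.** Since $B$ is regular of degree $r(\mathcal F_2)$, the graph $P$ is regular of degree $r(\mathcal F_0)$, as is $P_0$. Thus $L=R\setminus P$ has the same degrees as $L_0$. The uncovered edges are exactly $A\cup L$, and by Proposition 8 they decompose into the members of $\mathcal F_1$. ∎
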